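\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathsf d}
\newcommand{\sC}{\mathsf C}
\newcommand{\sB}{\mathsf B}
\newcommand{\bz}{\mathbf z}
\newcommand{\bze}{\boldsymbol\zeta}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{\bf On the density and correlations of complex eigenvalues for time-reversal invariant random matrices with prescribed singular values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $A=U\sqrt G$, where $G\ge0$ is a fixed diagonal matrix and $U$ is drawn from Dyson's circular orthogonal or circular symplectic ensemble. In the orthogonal case we express the mean eigenvalue density at finite size as an explicit triple integral, which solves a problem of Wei and Fyodorov. In both cases, for any bounded sequence of matrices $G$ whose diagonal entries have variance bounded below, we prove that all local correlation functions converge, in the bulk and at the edge, jointly with the eigenvector overlaps. The limits are explicit and do not depend on $G$. The single ring theorem for these ensembles follows.
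\end{abstract}

\section{Introduction}

Wei and Fyodorov \cite{WF} computed the mean eigenvalue density of $U\sqrt G$ when $U$ is Haar distributed on the unitary group. Much more is now known about that ensemble. Its eigenvalues fill a single ring \cite{FZ,GKZ,RV} according to the law of Haagerup and Larsen \cite{HL}. This law holds down to the optimal scale \cite{BES}, and the joint eigenvalue density is given by a spherical transform \cite{KK}. These results use the invariance of $U$ under independent left and right rotations. In this paper we treat the other two circular ensembles, COE and CSE, which have no such invariance.

The motivation comes from chaotic scattering. There $U$ is the evolution operator of a closed system, $\sqrt G$ describes the losses, and the eigenvalues of $A$ are resonances. Most systems of interest, dielectric microresonators among them \cite{KNS}, are invariant under time reversal. Then $U$ should be taken from the COE, or from the CSE for half-integer spin. The COE problem was singled out in \cite{WF} as the physically most common case, and was left open.

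For these choices of $U$, the matrix $A$ is unitarily similar to a complex symmetric, or complex self-dual, matrix chosen uniformly among those with given singular values. It thus belongs to the symmetry class AI$^\dagger$ or AII$^\dagger$. Each of these classes is conjectured to have its own universal local statistics, different from those of the Ginibre ensemble, both in the bulk \cite{HKKU} and at the edge \cite{AAKP}. Our main result, {\bf Theorem 2.2}, proves this universality for matrices with prescribed singular values and computes the limits. {\bf Theorem 2.1} is the exact formula asked for in \cite{WF}.

Earlier analytic results that we know of concern either weak losses or Gaussian matrices. Sommers, Fyodorov and Titov \cite{SFT} found the limiting resonance density for a real symmetric Hamiltonian with finitely many open channels. Killip and Kozhan \cite{KiKo} solved the rank-one case for the circular ensembles. For Gaussian complex symmetric matrices, Akemann, Fyodorov and Savin \cite{AFS} obtained the joint law of one eigenvalue and its eigenvector, and conjectured that its limits are universal. The Gaussian joint densities in both classes have been identified with Calogero scattering states \cite{XC}, and bulk pair correlations and mean overlaps have been derived by the replica method \cite{CXLR,CXR}.

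Our proof uses several known ideas. The Kac--Rice approach to non-Hermitian eigenvectors is due to Fyodorov \cite{Fy}; we apply it to invariant subspaces. Conditioning on a few eigenvectors and then combining a duality formula with Laplace's method is the strategy of Maltsev and Osman \cite{MO} for matrices with a Gaussian component. Our duality is a version of Zirnbauer's colour-flavour transformation \cite{Z}. We prove it by dual pairs, as is done for the orthogonal group in \cite{WK}; see \cite{Fo} for related Gaussian identities. Our ensembles have no Gaussian component, and the main difficulty is to control all possible configurations of the eigenvectors. This is done by the determinant inequality \eqref{eq:key}.

\section{Statement of the Main Results}

Put $(\epsilon,\dd)=(1,1)$ for the COE and $(\epsilon,\dd)=(-1,2)$ for the CSE, and let $n=\dd N$. Let $\mathcal S_p$ be the space of complex $p\times p$ matrices with $M^T=\epsilon M$. Let $J=I_N$ in the first case and $J=I_N\otimes\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ in the second. With $V$ Haar distributed on $\mathrm U(n)$, define
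\[
W=V^TJV,\qquad U=W^{-1}J,\qquad G=\diag(g_1,\dots,g_N)\otimes I_\dd,\qquad D=J\sqrt G .
\]
Then $U$ is a COE or CSE matrix and $A=U\sqrt G=W^{-1}D$, with $W,D\in\mathcal S_n$.

Almost surely each nonzero eigenvalue has algebraic and geometric multiplicity $\dd$, and we count it once. Indeed, for $\dd=2$ the determinant of $zW-D$ is the square of a Pfaffian and the kernel has even dimension. In both cases, taking $V$ diagonal shows that the discriminant of the nonzero roots does not vanish identically.

We write $\av\varphi=N^{-1}\sum_j\varphi(g_j)$. The norm $\|\cdot\|$ is the Frobenius norm, and all volumes on spaces and groups of matrices are induced by it. For $z\ne0$ and $0\le y\le1$ set
\[
\tilde g_j=g_j/|z|^2,\qquad h_j=y+(1-y)\tilde g_j .
\]
The exact formula involves two more real variables $w,\kappa$ and the functions
\begin{gather*}
u_j^\pm=\frac1{1+\tilde g_j+i\kappa(1-\tilde g_j)\mp2w\sqrt{\tilde g_j}},\qquad
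p_j=\sqrt{y(1-y)}\,\frac{(\tilde g_j-1)^2}{h_j},\qquad q_j=\frac{(\tilde g_j-1)\sqrt{\tilde g_j}}{h_j},\\
\mathcal W=\Big(\sum_jp_j(u_j^++u_j^-)\Big)^2+\Big(\sum_jq_j(u_j^+-u_j^-)\Big)^2
+2\sum_j\Big[p_j^2\big((u_j^+)^2+(u_j^-)^2\big)+q_j^2(u_j^++u_j^-)^2\Big].
\end{gather*}

\begin{theorem}\label{th:exact}
Let $U$ be a COE matrix of size $N\ge3$, and let $g_1,\dots,g_N\ge0$. On the set $|z|^2\notin\{0,g_1,\dots,g_N\}$ the mean empirical eigenvalue distribution of $U\sqrt G$ has the density
\[
\rho(z)=\frac{2^N}{8\pi^2|z|^2}\int_0^1\!dy\int_0^1\!dw\int_{\mathbb R}\!d\kappa\;
y(1-y)\,w(Nw^2-2)(1-w^2)^{\frac N2-2}\;\mathcal W\prod_{j=1}^Nh_j\sqrt{u_j^+}\sqrt{u_j^-},
\]
where the square roots are principal.
\end{theorem}

We now let $N\to\infty$ and allow the $g_j$ to depend on $N$. The only assumption is that, for a fixed $\alpha>0$,
\begin{equation}\label{eq:H}
0\le g_j\le1/\alpha,\qquad \av{g^2}-\av g^2\ge\alpha .
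\end{equation}
Choose a point $z=z_0\neq0$, which may also depend on $N$. Let $y\in[0,1]$ maximize the strictly concave function $y\mapsto\av{\log h}$, and put
\[
a=\av{\tilde g/h^2},\qquad v=\av{(1-\tilde g)^2/h^2},\qquad \lambda=na/v .
\]
There are two regimes, each with a second scale $\mu$:
\begin{align*}
\text{bulk:}&\quad |z_0|\ge\alpha,\quad \alpha\le y\le1-\alpha, &&\mu=ny(1-y)v/a;\\
\text{edge:}&\quad |z_0|^2=\av g,\ \text{ so that }y=a=1, &&\mu=\sqrt{nv}.
\end{align*}

Fix $k\ge1$ and put $m=\dd k$ and $s=\dim_\C\mathcal S_m=m(m+\epsilon)/2$. Given a set of $k$ distinct nonzero eigenvalues $z_1,\dots,z_k$, let the columns of $X\in\C^{n\times m}$ be an orthonormal basis of the sum of their eigenspaces. Define $m\times m$ matrices by
\begin{equation}\label{eq:TC}
AX=XT,\qquad C=X^TWX,\qquad \tau=\sqrt\lambda\,(T/z_0-1),\qquad \sC=\sqrt\mu\,C,\qquad S=\sC^*\sC .
\end{equation}
The pair $(\tau,\sC)$ is defined up to $(\tau,\sC)\mapsto(Q^*\tau Q,Q^T\sC Q)$ with $Q\in\mathrm U(m)$. The eigenvalues of $\tau$ are the rescaled points $\zeta_i=\sqrt\lambda(z_i/z_0-1)$. The pair also determines the eigenvector overlaps. If $\pi_i$ are the spectral projectors of $\tau$, then those of $A$ are $\mathsf P_i=X\pi_iC^{-1}X^TW$, and $\tr\mathsf P_i\mathsf P_j^*=\mu\tr\pi_iS^{-1}\pi_j^*$.

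To describe the limit, write $\tau=\sC^{-1}\sB$ with $\sB,\sC\in\mathcal S_m$, and set
\[
d\nu=|\det\sC|^{-2m}\,d\sB\,d\sC .
\]
List the eigenvalues of $\tau$ with multiplicity as $\zeta_1,\dots,\zeta_m$, and put $\bze=I_2\otimes\diag(\zeta_1,\dots,\zeta_m)$. Let
\[
\Omega=\begin{pmatrix}0&I_m\\-\epsilon I_m&0\end{pmatrix},\qquad
\mathcal Z=\{Z\in\C^{2m\times2m}:Z\Omega=\Omega\bar Z\},\qquad \mathcal O=\mathcal Z\cap\mathrm U(2m).
\]
For the COE, $\mathcal Z$ is a copy of the quaternion $m\times m$ matrices and $\mathcal O\cong\mathrm{Sp}(m)$. For the CSE it is a copy of the real $2m\times2m$ matrices and $\mathcal O\cong\mathrm O(2m)$.

For square matrices $M_1,\dots,M_m$ of equal size write $[M_i]=\left(\begin{smallmatrix}0&M\\-M^T&0\end{smallmatrix}\right)$, where $M=\diag(M_1,\dots,M_m)$. On such matrices $Z$ acts as $Z\otimes I$. For $m\times m$ matrices $P_1,\dots,P_m,C$ define
\[
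\Pi(P_i;C;Z)=\prod_{i=1}^m|\det P_i|^2\;\det\big(1+[CP_i^{-1}]^*\,Z\,[CP_i^{-1}]\,Z^T\big)^{1/2}.
\]
The square root is the polynomial in $Z$ equal to $1$ at $Z=0$. By Section 3.1, $\Pi$ extends polynomially to singular $P_i$. In the bulk put
\begin{align*}
\mathcal V&=\tfrac12\tr\big[(\tau+\tau^*)^2+S\big],\\
\mathcal I&=\pi^{m^2-\epsilon m/2}\int_{\mathcal O}e^{\frac14\tr(\bar\bze+O\bze O^*)^2}\,\Pi(\zeta_i-\tau;\sC;O)\,dO,
\end{align*}
and at the edge put
\begin{align*}
\mathcal V&=\tfrac12\tr\big[(\tau+\tau^*)^2-(\tau+\tau^*)S+\tfrac12S^2\big],\\
\mathcal I&=\int_{\mathcal Z}e^{-\frac14\tr(ZZ^*)^2-\frac12\tr(\bar\bze ZZ^*+\bze Z^*Z)}\,\Pi(\zeta_i-\tau+S;\sC;Z)\,dZ .
\end{align*}

\begin{theorem}\label{th:main}
Let $U$ be a COE or CSE matrix, assume \eqref{eq:H}, and let $z_0$ be in the bulk or at the edge. Let $f(\tau,\sC)$ be bounded, continuous and $\mathrm U(m)$-invariant, and let it vanish when the spectral radius of $\tau$ exceeds some constant. Then
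\begin{equation}\label{eq:main}
\lim_{N\to\infty}\E\sum_{\{z_1,\dots,z_k\}}f(\tau,\sC)
=\frac{\prod_{j=1}^{m-1}j!}{(2\pi)^{2m^2+2s+m/2}}\int f\,e^{-\mathcal V}\,\mathcal I\;d\nu .
\end{equation}
In particular, for every $k$ the $k$-point correlation measure of the rescaled eigenvalues converges vaguely. Its limit depends only on the ensemble and on the regime.
\end{theorem}

\noindent{\bf Remark} (inner edge). Suppose also that $g_j\ge\alpha$ and $|z_0|^2=\av{1/g}^{-1}$, so that $y=0$. The matrix $A^{-1}$ is similar to $U^{-1}G^{-1/2}$, and $U^{-1}$ has the law of $U$. Hence the eigenvalue correlations at $z_0$ converge to the edge limit reflected by $\zeta\mapsto-\zeta$.

\medskip
\noindent{\bf Remark} (random singular values). The theorem holds along every admissible sequence, so it is uniform in $G$ and $z_0$. It therefore extends to random $G$ independent of $U$, provided the hypotheses fail with probability $O(N^{-l})$ for every $l$. The Gaussian measure on $\mathcal S_n$ is such a mixture, by the standard concentration estimates. So the limits in \eqref{eq:main} are those of the Gaussian classes AI$^\dagger$ and AII$^\dagger$.

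\medskip
\noindent Example 1 {\bf(one eigenvalue and its Petermann factor).} For $k=1$ we have $\tau=\zeta I_\dd$, and the Petermann factor is $\mathsf K=\|\mathsf P_1\|_{\rm op}^2=\dd\mu/\tr S$. In the bulk $\Pi=|\det\sC|^{2m}$, and the volume of $\mathcal O$ is $2^{5/2}\pi^2$ for the COE and $256\pi^4$ for the CSE. The limiting intensity is therefore
\begin{equation}\label{eq:k1}
\frac{d^2\zeta}{\pi\dd}\cdot xe^{-x}\,dx,\qquad x=\frac{\dd\mu}{2\mathsf K}.
\end{equation}
At the COE edge $ZZ^*=tI_2$ and $\Pi=S^2+St$. With $\xi=2\re\zeta$ and $S=\mu/\mathsf K$, the intensity is
\[
\frac{S\,e^{\xi S/2-S^2/4}}{4\pi\sqrt{2\pi}}\Big(\int_0^\infty t(S+t)e^{-(t+\xi)^2/2}\,dt\Big)\,d^2\zeta\,dS .
\]
For the COE these two laws coincide with the Gaussian ones found in \cite{AFS} and conjectured there to be universal.

\begin{corollary}\label{cor:ring}
Suppose that the $g_j$ are uniformly bounded and that $N^{-1}\sum_j\delta_{g_j}$ converges weakly to a law $\chi$ which is not a point mass. For the COE and the CSE, the empirical eigenvalue distribution of $A$ converges in probability to the rotation invariant law $\mathfrak m$ given by
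\[
\mathfrak m(|z|\le r)=\operatorname*{arg\,max}_{0\le y\le1}\int\log\big(yr^2+(1-y)g\big)\,d\chi(g),\qquad r>0 .
\]
\end{corollary}

\noindent This is the Haagerup--Larsen law.

\medskip
\noindent Example 2 {\bf(truncations).} Let a fraction $p\in(0,1)$ of the $g_j$ equal $1$ and let the others vanish. The nonzero eigenvalues of $A$ are then those of a principal block of $U$. One finds $\mathfrak m(|z|\le r)=(1-p)/(1-r^2)$ for $r^2\le p$, as for truncated Haar unitary matrices \cite{ZS}. Theorem \ref{th:main} gives the local statistics at every point with $0<|z_0|^2\le p$.

\section{Steps of the proof}

\subsection{Colour-flavour transformation}

Consider the exterior algebra of a space with orthonormal basis $(\psi_l)$, with its usual scalar product. Let $\Lambda(Z)$ be the map induced on it by a linear map $Z$. For antisymmetric $\mathcal M$ put $e(\mathcal M)=\exp(\frac12\sum\mathcal M_{ll'}\psi_l\wedge\psi_{l'})$. We use the standard identities
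\begin{equation}\label{eq:gauss}
\Lambda(Z)e(\mathcal M)=e(Z\mathcal MZ^T),\qquad
\langle e(\mathcal M'),e(\mathcal M)\rangle=\det(1+\mathcal M'^*\mathcal M)^{1/2}.
\end{equation}
The vector $\omega(P_i;C)=\prod_i\det P_i\cdot e([CP_i^{-1}])$ is polynomial in its arguments, because its coefficients are, up to sign, products of maximal minors of the matrices $\binom{P_i}{C}$. By \eqref{eq:gauss},
\begin{equation}\label{eq:omega}
\Pi(P_i;C;Z)=\langle\omega,\Lambda(Z)\omega\rangle,\qquad \|\omega\|^2=\prod_i\det(P_i^*P_i+C^*C).
\end{equation}
On $\C^{2m}\otimes\C^n$ put $e_W=e(\Omega\otimes W)$, so that $\langle e_W,e([M_i])\rangle=\prod_i\det(1+W^*M_i)$. Let $\varpi_n$ be the probability measure on $\mathcal Z$ proportional to $\det(1+ZZ^*)^{-n/2-2m}dZ$. Since $\dim_{\mathbb R}\mathcal Z=4m^2$, the constant of proportionality is asymptotic to $(n/2\pi)^{2m^2}$.

\begin{lemma}\label{lem:cft}
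For any integer $m\ge1$ and any $\xi$ in the exterior algebra of $\C^{2m}\otimes\C^n$,
\[
\E\,|\langle e_W,\xi\rangle|^2=\int_{\mathcal Z}\langle\xi,\Lambda(Z)\xi\rangle\,d\varpi_n(Z).
\]
\end{lemma}

\begin{proof}
Represent an operator by its Berezin kernel $\mathsf k(\psi,\psi')$, which acts by $\xi\mapsto\int d\psi'\,\mathsf k(\psi,\psi')\xi(\psi')$. Kernels lie in the exterior algebra of $\C^{4m}\otimes\C^n$. Let $\mathcal O'\subset\mathrm U(4m)$ be the stabilizer of $\Omega\oplus\Omega$. It is isomorphic to $\mathrm{Sp}(2m)$ or to $\mathrm O(4m)$.

For unitary antisymmetric $\mathcal M$ we have $\langle e(\mathcal M),\xi\rangle=(\operatorname{Pf}\mathcal M)^{-1}\int d\psi\,e(\mathcal M)\wedge\xi$, as one checks on the normal form of $\mathcal M$. So the kernel of $\E|e_W\rangle\langle e_W|$ is
\[
\mathsf k_1=\pm\E\big[(\det W)^{-m}\,e((\Omega\oplus\Omega)\otimes W)\big].
\]
The kernel of $\Lambda(Z)$ is $\prod_l(\psi_l'-Z\psi_l)=\det(1+Z^*Z)^{n/2}\Lambda(O_Z)\prod_l\psi_l'$, where
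\[
O_Z=\begin{pmatrix}1&-Z\\Z^*&1\end{pmatrix}\diag(1+ZZ^*,1+Z^*Z)^{-1/2}\in\mathcal O'.
\]
The subgroup $\mathcal O\times\mathcal O$ fixes $\prod_l\psi_l'$; for $\epsilon=-1$ this uses that $n$ is even. In the chart $Z$, the invariant measure on the Grassmannian $\mathcal O'/(\mathcal O\times\mathcal O)$ is $\det(1+ZZ^*)^{-2m}dZ$. Hence the kernel $\mathsf k_2$ of $\int\Lambda(Z)d\varpi_n$ is a multiple of $\int_{\mathcal O'}\Lambda(O)\prod_l\psi_l'\,dO$.

Both $\mathsf k_1$ and $\mathsf k_2$ are fixed by $\mathcal O'$ and transform under $\mathrm U(n)$ by the character $\det^{2m}$. By skew Howe duality \cite{Howe}, the vectors that transform by this character form an irreducible representation of $\mathrm U(4m)$. Since $(\mathrm U(4m),\mathcal O')$ is a symmetric pair, the $\mathcal O'$-fixed vectors in an irreducible representation span at most a line \cite{Hel}. The two operators are therefore proportional. Both have diagonal entry $1$ at the vector $\xi=1$.
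\end{proof}

Let $M\in\mathcal S_n$ and $\bz=I_2\otimes\diag(z_1,\dots,z_m)$. Then $[-M/z_i]=-\bz^{-1}\Omega\otimes M$. Since $\Omega Z^T=Z^*\Omega$ on $\mathcal Z$, we get
\begin{equation}\label{eq:vac}
\big\langle e([-M/z_i]),\Lambda(Z)\,e([-M/z_i])\big\rangle=\det\big(1+\bar\bz^{-1}Z\bz^{-1}Z^*\otimes M^*M\big)^{1/2}.
\end{equation}

\subsection{Counting invariant subspaces}

For fixed $N$, the expected sums of continuous test functions in Theorems \ref{th:exact} and \ref{th:main} are continuous in $G$. So are the scales $\lambda,\mu$ and the formula for $\rho$. It therefore suffices to treat Lebesgue-almost every $(g_1,\dots,g_N)$, and we assume $G>0$.

The eigenspaces of $A$ are mutually orthogonal for the bilinear form $W$. Hence the sums of $k$ eigenspaces are exactly the $m$-dimensional invariant subspaces with $\det C\neq0$. We may also assume that, almost surely, all of them satisfy $C^*C<1$. To see this, note that $(W,D)$ is unitarily congruent to $(J,M)$, where $M$ has a density on $\mathcal S_n$ if $(g_j)$ has a density. The pairs consisting of $M$ and a nondegenerate invariant subspace form a vector bundle over an open part of the Grassmannian. Its complex dimension is $m(n-m)+\dim\mathcal S_m+\dim\mathcal S_{n-m}=\dim\mathcal S_n$. For $n\ge2m$ the subspaces with $\det(1-C^*C)=0$ form a null set, and so do the corresponding $M$.

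Put
\[
n'=n-2m,\qquad \mathsf v_p=\int_{\C^{p\times m}}\delta(X^*X-1)\,dX,\qquad
\mathsf w_n=\int_{\mathcal S_m\cap\{C^*C<1\}}\det(1-C^*C)^{(n'-\epsilon)/2}\,dC .
\]
Let $A'$ be the compression of $A$ to the orthogonal complement of the columns of $X$. Let $z_1,\dots,z_m$ be the eigenvalues of $T$ with multiplicity, let $R=T^{-1}$, and define
\[
\Phi=\E\Big[\prod_{i=1}^m|\det(z_i-A')|^2\ \Big|\ WX=DXR\Big].
\]

\begin{proposition}\label{prop:KR}
Let $n>2m$ and let $f\ge0$ be invariant. With $T=C^{-1}X^TDX$ on the right,
\[
\E\sum f(T,C)=\frac1{\mathsf w_n\mathsf v_m\mathsf v_{n-m}}\int_{C^*C<1}\frac{dC}{|\det C|^{2m}}\int
\frac{f\,\Phi\;\delta(X^*X-1)\,\delta(X^*GX-T^*T)}{|\det T|^{2n-4m}\det(1-C^*C)^{(n'+\epsilon)/2}}\,dX .
\]
\end{proposition}

\begin{proof}
We count the solutions $(\operatorname{span}X,R)$ of $WX-DXR=0$. Let $X_\perp$ complete $X$ to a unitary matrix, and vary $X$ by $X_\perp\Xi$ and $R$ by $R'$. After multiplication by $W^{-1}$, the differential is $X_\perp\Xi-AX_\perp\Xi R-XTR'$. It is block triangular, with real Jacobian
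\[
\mathcal J=|\det T|^{4m-2n}\prod_i|\det(z_i-A')|^2,
\]
and $\mathcal J\ne0$ at the solutions we count. The volume on the Grassmannian is $\mathsf v_m^{-1}\delta(X^*X-1)dX$. Thus
\begin{equation}\label{eq:count}
\sum f=\mathsf v_m^{-1}\int f\,\mathcal J\,\delta(WX-DXR)\,\delta(X^*X-1)\,dX\,dR .
\end{equation}

For fixed $X$, the block $C=X^TWX$ has density $\mathsf w_n^{-1}\det(1-C^*C)^{(n'-\epsilon)/2}$ on $\mathcal S_m$. This is the classical law of the reflection block of a COE or CSE matrix \cite{Fo06}. Put $Y=WX$. Given $C$, the matrix $X_\perp^TY$ is uniform among those with Gram matrix $1-C^*C$. Let $\pi^\perp$ be the projection onto $\mathcal S_m^\perp$, and let $\mathcal F_X(Y)=(Y^*Y-1,\pi^\perp X^TY)$. The law of $Y$ is then
\[
(\mathsf w_n\mathsf v_{n-m})^{-1}\det(1-C^*C)^{-(n'+\epsilon)/2}\,\delta(\mathcal F_X(Y))\,dY .
\]
Averaging \eqref{eq:count} evaluates this expression at $Y=DXR$. With $B=X^TDX$ and $C=BR$ we have
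\[
\delta(\pi^\perp BR)\,dR=|\det B|^{-2m}dC,\qquad \delta(R^*X^*GXR-1)=|\det T|^{2m}\delta(X^*GX-T^*T),
\]
and the formula follows.

These operations are instances of the coarea formula, because all the maps involved are submersions where $\mathcal J\ne0$, $\det C\ne0$ and $C^*C<1$. Indeed, $\mathcal F_X$ is a submersion when $C^*C<1$. Since $\mathcal F_X(WX)=0$ for every frame $X$, the differential of $(X,R)\mapsto\mathcal F_X(DXR)$ is the composition of $d\mathcal F_X$ with the surjective differential of $DXR-WX$. At points where this map is not a submersion, $\Phi$ therefore vanishes.
\end{proof}

We next compute $\Phi$. The condition $WX=Y$ implies $W\bar Y=\epsilon\bar X$. Put $K=(1-C^*C)^{1/2}$ and $X'=(\bar Y-X\bar C)\bar K^{-1}$, and complete $(X,X')$ to a unitary matrix $F$. Then
\begin{equation}\label{eq:blocks}
F^TWF=\begin{pmatrix}C&\epsilon K^T&0\\K&-\bar C&0\\0&0&W'\end{pmatrix},\qquad
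F^TDF=\begin{pmatrix}CT&\epsilon(KT)^T&0\\KT&E&\epsilon b^T\\0&b&D'\end{pmatrix}.
\end{equation}
This defines $E$, $b$ and $D'$, which are fixed by the conditioning. By invariance, $W'$ has the law of $W$ in size $n'$. Substituting $Y=DXR$ in $E=X'^TDX'$ gives
\begin{equation}\label{eq:E}
K^T\bar EK=R^TX^TGDXR-\bar TC-CT^*+C^T\bar C\bar TC .
\end{equation}

Since $CT=T^TC$, the first block row of $F^T(zW-D)F$ is $(z-T)^T(C,\epsilon K^T,0)$. Remove the factor $(z-T)^T$. Then multiply the first block column by $K$ and subtract the second one multiplied by $\epsilon C$. As $CK=K^TC$, we obtain
\begin{equation}\label{eq:detA}
\begin{gathered}
|\det(z-A')|=\big|\det P(z)\,\det\big(zW'-D'+bCP(z)^{-1}b^T\big)\big|,\\
P(z)=K(z-T)K+zC^*C+\epsilon EC .
\end{gathered}
\end{equation}
Put $P_i=z_iP(z_i)$ and $\mathcal D=[-D'/z_i]$, and let $b$ act as $I_{2m}\otimes b$. Lemma \ref{lem:cft} yields
\begin{equation}\label{eq:Phi}
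\Phi=|\det T|^{2n-6m}\int\langle\xi,\Lambda(Z)\xi\rangle\,d\varpi_{n'}(Z),\qquad
\xi=\big(\Lambda(b)\,\omega(P_i;C)\big)\wedge e(\mathcal D).
\end{equation}
By continuity this also holds when some $P_i$ is singular.

\subsection{The exact density}

We prove Theorem \ref{th:exact}. By scaling and rotation take $z=T=1$, so that $g_j\ne1$. Here $\epsilon=m=1$. Write $x$ for $X$, so that $Y=Dx$ and $C=c=x^TDx$. With $e_0=\bar c+E$ and $\tilde D=D'-bb^T/e_0$, formula \eqref{eq:detA} reads $|\det(1-A')|=|c\,e_0\det(W'-\tilde D)|$. Since $ZZ^*=tI_2$, Lemma \ref{lem:cft} and \eqref{eq:vac} give
\[
\Phi=N(N+1)|c|^2\int_0^\infty\frac{\Psi(t)\,dt}{(1+t)^{N+2}},\qquad \Psi(t)=t|e_0|^2\det(1+t\tilde D^*\tilde D).
\]

To find $\Psi$, let $Q$ be the orthogonal projection onto $\operatorname{span}(x,\bar Y)$, and put
\begin{equation}\label{eq:herm}
\mathcal H=\begin{pmatrix}1&-\sqrt t\,D^*\\\sqrt t\,D&1\end{pmatrix},\qquad
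\mathcal H_0=\begin{pmatrix}Q&-\sqrt t\,(WQ)^*\\\sqrt t\,WQ&\bar Q\end{pmatrix}.
\end{equation}
Both $\mathcal H-\mathcal H_0$ and its adjoint vanish on $\mathcal X_0=\operatorname{span}\{(x,0),(0,\bar x)\}$. By \eqref{eq:blocks} and a Schur complement, $\Psi(t)$ is the determinant of $\mathcal H-\mathcal H_0$ on $\mathcal X_0^\perp$. So $\Psi(t)=\det(\mathcal H-\mathcal H_0+\pi_0)$, where $\pi_0$ projects onto $\mathcal X_0$.

The operator $\mathcal H_0$ is supported on the four-dimensional range $\mathcal X$ of $Q\oplus\bar Q$, where its determinant is $(1+t)^2$. Also $\pi_0\mathcal H_0\mathcal H^{-1}=\pi_0$. Hence
\[
\Psi(t)=\frac{\det\mathcal H}{(1+t)^2}\det\nolimits_{\mathcal X}\big[\mathcal H_0\mathcal H^{-1}(\mathcal H-\mathcal H_0+\pi_0)\big]
=\frac{\det\mathcal H}{(1+t)^2}\det\nolimits_{\mathcal X\ominus\mathcal X_0}\big[\mathcal H_0(1-\mathcal H^{-1}\mathcal H_0)\big].
\]
We evaluate the last determinant on the vectors $(\bar Y,0)$ and $(0,Y)$. Their projections onto $\mathcal X\ominus\mathcal X_0$ are orthogonal and have squared length $1-|c|^2$. The operator $\mathcal H_0^*$ sends them to $(D\bar x,-\sqrt t\,\bar x)$ and $(\sqrt t\,x,Dx)$. The operator $1-\mathcal H^{-1}\mathcal H_0$ sends them to
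\[
\frac{G-1}{1+tG}\,(tD\bar x,\sqrt t\,\bar x)\quad\text{and}\quad\frac{G-1}{1+tG}\,(-\sqrt t\,x,tDx).
\]
Taking scalar products gives
\[
\Psi(t)=\frac{t\prod_j(1+tg_j)}{(1-|c|^2)^2}\bigg[\frac t{(1+t)^2}\Big(\sum_j\frac{(g_j-1)^2|x_j|^2}{1+tg_j}\Big)^2+\Big|\sum_j\frac{(g_j-1)\sqrt{g_j}\,x_j^2}{1+tg_j}\Big|^2\bigg].
\]

Substitute $t=(1-y)/y$, and write $\mathcal Q=(\sum p_j|x_j|^2)^2+|\sum q_jx_j^2|^2$ and $r=\frac12x^*(1+G)x$. In Proposition \ref{prop:KR} we have $dC/|C|^2=d^2z/|z|^2$ and $\mathsf w_N\mathsf v_1\mathsf v_{N-1}=2\pi^{N+1}/(N-1)!$. Therefore
\begin{equation}\label{eq:rhox}
N\rho(1)=\frac{(N+1)!}{2\pi^{N+1}}\int_0^1dy\;y(1-y)\prod_jh_j\int\frac{|c|^2\,\mathcal Q\;\delta(r-1)\,\delta(x^*(G-1)x)}{(r^2-|c|^2)^{(N+3)/2}}\,dx .
\end{equation}

It remains to make the $x$-integral Gaussian. Lorentz invariance in $(r,c)$ reduces the identity
\[
\int_{|w|<1}\frac{(1-|w|^2)^{N/2}\,d^2w}{(r-\re\bar wc)^{N+3}}=\frac{2\pi}{N+2}\,(r^2-|c|^2)^{-(N+3)/2}
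\]
to the case $c=0$, where it is immediate. The Laplacian in $w$ of $(r-\re\bar wc)^{-N-1}$ is $(N+1)(N+2)|c|^2(r-\re\bar wc)^{-N-3}$. For $N\ge3$ we may integrate by parts twice, and get
\[
\frac{|c|^2}{(r^2-|c|^2)^{(N+3)/2}}=\frac N{2\pi(N+1)}\int_{|w|<1}\frac{(N|w|^2-2)(1-|w|^2)^{N/2-2}}{(r-\re\bar wc)^{N+1}}\,d^2w .
\]
Insert this in \eqref{eq:rhox} and absorb the phase of $w$ into $x$. By homogeneity, $\delta(r-1)(r-w\re c)^{-N-1}$ may be replaced by $e^{-r+w\re c}/N!$. Finally write
\[
\delta(x^*(G-1)x)=\frac1{4\pi}\int_{\mathbb R}e^{i\kappa x^*(G-1)x/2}\,d\kappa .
\]
The weight is now a product of complex-valued Gaussian weights in $\re x_j$ and $\operatorname{Im}x_j$, with variances $u_j^+$ and $u_j^-$. By Wick's formula the $x$-integral equals $(2\pi)^N\mathcal W\prod_j\sqrt{u_j^+}\sqrt{u_j^-}$. The remaining integrals converge absolutely, since $|u_j^\pm|=O((1+|\kappa|)^{-1})$ uniformly in $w$. Collecting the constants proves Theorem \ref{th:exact}. \hfill$\Box$

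\subsection{Integration over $Z$}

We turn to Theorem \ref{th:main}. By scaling and rotation take $z_0=1$. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$, and small constants $c>0$, may depend on $\alpha$, $k$ and $f$. We may assume $z_i=1+O(n^{-1/2})$. Since $T^*T=X^*GX$, both $T$ and $R$ are bounded. Put
\[
\theta=y(1-y),\quad t=\frac{1-y}y,\quad \phi=\av{\log h},\quad \beta=\sqrt{\lambda/\mu},\quad \ell=1+\|\tau\|+\|\sC\| .
\]
We have $h_j,a,v\asymp1$. Also $\beta\asymp1$ in the bulk and $\beta\asymp n^{1/4}$ at the edge. In both regimes $\av{(1-g)/h}=0$, which gives
\begin{equation}\label{eq:mom}
\av{1/h}=\av{g/h}=1,\qquad a=1-\theta v,\qquad \av{h^{-2}}=a+(1-y)v .
\end{equation}
Normalize $\Phi$ by
\[
\Phi=\mathcal N\,|\det T|^{2ny}e^{nm\phi}\,\hat\Phi,\qquad \mathcal N=a^{2s}\mu^{\epsilon m}(nv)^{-\epsilon m/2}.
\]

\begin{lemma}\label{lem:ferm}
\emph{(i)} Uniformly in $X,T,C$, we have $\hat\Phi\lesssim|\det\sC|^{2\dd}(\ell+\beta\|E\|)^{O(1)}$.

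\emph{(ii)} Fix $(\tau,\sC)$. Suppose that, for the finitely many bounded functions $\varphi$ used in the proof,
\begin{equation}\label{eq:lln}
X^*\varphi(G)X=\av{\varphi/h}+o(1),\qquad X^T\varphi(G)DX=o(1).
\end{equation}
At the edge suppose also that $X^TGDX=(1+v)C+o(n^{-1/4})$. Then $\hat\Phi\to(2\pi)^{-2m^2}\mathcal I$.
\end{lemma}

\begin{proof}
By homogeneity, $\omega(P_i;C)=\lambda^{-m^2/2}\Lambda(\beta^{1/2})\hat\omega$, where $\hat\omega=\omega(\sqrt\lambda P_i;\sC)$. Write $G'=D'^*D'$ and $\psi(x)=\av{\log(1+ge^x)}$.

\emph{Step 1: the size of $\hat\omega$.} Put $\mathsf D(M)=\det(M^*M+\sC^*\sC)$. Since $K-1=-(1+K)^{-1}C^*C$, we can write $P(z)=K(z-T)+\Theta C$ with $\|\Theta\|\lesssim\|C\|+\|E\|$. So \eqref{eq:omega} gives
\[
\|\hat\omega\|^2\lesssim(\ell+\beta\|E\|)^{O(1)}\prod_{i=1}^m\mathsf D(\zeta_i-\tau).
\]
Let $M_1,M_2$ be products of some of the factors $\zeta_i-\tau$. Then $\sC M_2=M_2^T\sC$. Hence, for $x,x'\in\C^m$,
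\[
|\sC x|^2+|M_2x-x'|^2+|\sC x'|^2+|M_1x'|^2\lesssim\ell^{O(1)}\big(|\sC x|^2+|M_1M_2x|^2+|M_2x-x'|^2\big).
\]
The Hermitian form on the left has determinant at least $\mathsf D(M_2)\mathsf D(M_1)$. The form in brackets has determinant $\mathsf D(M_1M_2)$. Thus $\mathsf D(M_1)\mathsf D(M_2)\lesssim\ell^{O(1)}\mathsf D(M_1M_2)$. For almost every $(\sB,\sC)$ the matrix $\tau$ is diagonalizable with $k$ distinct eigenvalues, so the product of the $k$ distinct factors $\zeta_i-\tau$ is zero. Since $\mathsf D(0)=|\det\sC|^2$, we conclude that
\begin{equation}\label{eq:ombound}
\|\hat\omega\|^2\lesssim|\det\sC|^{2\dd}(\ell+\beta\|E\|)^{O(1)} .
\end{equation}

\emph{Step 2: localization in $Z$.} Let $r_1,\dots,r_{2m}$ be the singular values of $Z$, and put $y_l=1/(1+r_l^2)$. We claim that
\begin{equation}\label{eq:Zbound}
\frac{|\langle\xi,\Lambda(Z)\xi\rangle|}{\det(1+ZZ^*)^{n'/2}}\lesssim
\frac{\|\hat\omega\|^2e^{nm\phi}}{\lambda^{m^2}|\det T|^{2n(1-y)}}\,\big(1+\beta\min(\|Z\|,\sqrt n)\big)^{O(1)}e^{-cn\sum_l(y_l-y)^2}.
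\end{equation}
We have $|\langle\xi,\Lambda(Z)\xi\rangle|^2\le\langle\xi,\Lambda(|Z|)\xi\rangle\langle\xi,\Lambda(|Z^*|)\xi\rangle$, so we may take $Z>0$. For fixed eigenvectors, the numerator is then a polynomial with nonnegative coefficients, of degree at most $n'$ in each $r_l$. So the left side is at most a constant times its value with $r_l$ replaced by $\min(r_l,\sqrt n)$, and we may assume $r_l\le\sqrt n$.

Exterior multiplication by a unit vector is a contraction. Hence
\[
\|\Lambda(Z^{1/2})\xi\|^2\lesssim\lambda^{-m^2}\|\hat\omega\|^2(1+\beta\|Z\|)^{O(1)}\prod_l\det(1+\tilde r_l^2G')^{1/2},
\]
where $\tilde r_l$ are the singular values of $Z^{1/2}\bz^{-1}Z^{1/2}$. By interlacing we may replace $G'$ by $G$. Comparing the norms of exterior powers shows that $\tilde r_l^2=r_l^2e^{\eta_l}$ with $\eta_l=O(n^{-1/2})$, and $\sum_l\eta_l=-4\log|\det T|$. Moreover $0\le\psi''\le1$, and $\psi'(\log r_l^2)=1-y+O(|y_l-y|)$ by \eqref{eq:mom}. The function $y'\mapsto\av{\log(y'+(1-y')g)}$ has second derivative at most $-c$ and is stationary at $y$. Therefore
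\[
\psi(\log\tilde r_l^2)-\log(1+r_l^2)\le\phi+(1-y)\eta_l-c(y_l-y)^2+O(1/n).
\]
Summing over $l$ proves \eqref{eq:Zbound}.

The measure $\det(1+ZZ^*)^{-2m}dZ$ is finite. In the bulk, \eqref{eq:Zbound} therefore confines $Z$ to distance $O(n^{-1/2})$ from $\sqrt t\,\mathcal O$, which has codimension $q=2m^2-\epsilon m$. At the edge it confines $Z$ to $\|Z\|=O(n^{-1/4})$. The resulting powers of $n$ in \eqref{eq:Phi} are $n^{2m^2-m^2-q/2}$ and $n^{2m^2-m^2-m^2}$ respectively, and each is comparable to $\mathcal N$. With \eqref{eq:ombound} this proves (i). It also shows that for (ii) it is enough to find the limit of the integrand on these scales.

\emph{Step 3: the limits of $\hat\omega$, $b$ and $G'$.} Under the assumptions of (ii), $X'=D\bar X+o(1)$. By \eqref{eq:E}, $E=o(1)$, and at the edge $\bar E=(v-1)C+o(n^{-1/4})$. So $\sqrt\lambda P_i$ tends to $\zeta_i-\tau$ in the bulk and to $\zeta_i-\tau+S$ at the edge. At the edge, the second block column of $F^TDF$ has Gram matrix $X'^*GX'=\av{g^2}+o(1)$. This gives $b^*b=v+o(1)$.

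In the bulk take $\mathcal H$ as in \eqref{eq:herm}. Compress $\mathcal H^{-1}$ to the columns of $(X,0)$, $(0,\bar X')$, $(0,\bar X)$, $(X',0)$. By \eqref{eq:lln} the result is, up to $o(1)$, a direct sum of two matrices
\[
y\begin{pmatrix}\av{h^{-2}}&\pm\sqrt t\,a\\\mp\sqrt t\,a&a\end{pmatrix}\otimes I_m .
\]
By \eqref{eq:mom} the $2\times2$ factor has determinant $ya$, and the lower right entry of its inverse is $\av{h^{-2}}/a$. The inverse of the compression is the Schur complement in $\mathcal H$ of the block containing $D'$. Comparing determinants, and then the entries indexed by $(X',0)$ and $(0,\bar X')$, gives
\begin{equation}\label{eq:schur}
\begin{gathered}
\frac{\det(1+tG')}{\det(1+tG)}=(ya)^{2m}+o(1),\\
b^*(1+tD'D'^*)^{-1}b=\frac{yv}a+o(1),\qquad b^TD'^*(1+tD'D'^*)^{-1}b=o(1).
\end{gathered}
\end{equation}
In both regimes the eigenvalue counting functions of $G$ and $G'$ differ by $O(1)$. So the logarithm of $\det(1+xG')/\det(1+xG)$ is uniformly Lipschitz in a complex neighbourhood of $x=t$.

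\emph{Step 4: the polynomial factor.} In the bulk write $Z=\sqrt t\,e^{H/2}\hat Z$, with $\hat Z\in\mathcal O$ and $H=H^*\in\mathcal Z$ of size $O(n^{-1/2})$. At the edge write $Z=(nv)^{-1/4}\hat Z$ with $\hat Z$ bounded. In both cases $\beta(yv/a)Z=\hat Z+o(1)$. We claim that
\begin{equation}\label{eq:wick}
\frac{\langle\xi,\Lambda(Z)\xi\rangle}{\langle e(\mathcal D),\Lambda(Z)e(\mathcal D)\rangle}=\lambda^{-m^2}\big(\langle\hat\omega,\Lambda(\hat Z)\hat\omega\rangle+o(1)\big).
\end{equation}
This is a statement about sesquilinear forms in $\hat\omega$ on a space of fixed dimension. The vectors $e(\mathcal M)$ with small $\mathcal M$ span the even part of the exterior algebra, so it suffices to test it on $e(\mathcal M')$ and $e(\mathcal M)$. For these, \eqref{eq:gauss} shows that the square of $\lambda^{m^2}$ times the left side equals
\[
\det\left(1+\beta\begin{pmatrix}0&-\mathcal M'^*\\Z\mathcal MZ^T&0\end{pmatrix}\mathcal K\right),\qquad
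\mathcal K=\begin{pmatrix}b^T&0\\0&b^*\end{pmatrix}\begin{pmatrix}1&-\mathcal D^*\\Z\mathcal DZ^T&1\end{pmatrix}^{-1}\begin{pmatrix}\bar b&0\\0&b\end{pmatrix}.
\]
In the bulk $Z\mathcal DZ^T=t\mathcal D+o(1)$ in operator norm, so $\mathcal K=yv/a+o(1)$ by \eqref{eq:schur}. At the edge the diagonal blocks of $\mathcal K$ are $v+o(1)$, while $\mathcal K_{12}=O(1)$ and $\mathcal K_{21}=O(n^{-1/2})$. The last two are multiplied by $\beta Z\mathcal MZ^T=O(n^{-1/4})$ and $\beta\mathcal M'^*=O(n^{1/4})$ respectively, so they drop out. In both regimes the determinant tends to $\det(1+\mathcal M'^*\hat Z\mathcal M\hat Z^T)$. The square roots equal $1$ at $\mathcal M=\mathcal M'=0$, and \eqref{eq:wick} follows.

\emph{Step 5: the exponential factor.} By \eqref{eq:vac} and Step 3, it remains to expand
\[
\mathcal B=\det\big(1+\bar\bz^{-1}Z\bz^{-1}Z^*\otimes G\big)^{1/2}\det(1+ZZ^*)^{-n/2}.
\]
At the edge $\av g=1$ and $\av{g^2}=1+v$, so
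\[
\log\mathcal B=-\tfrac12\tr(\bar\bze\hat Z\hat Z^*+\bze\hat Z^*\hat Z)-\tfrac14\tr(\hat Z\hat Z^*)^2+o(1).
\]
The remaining factors in \eqref{eq:Phi} multiply to $(n/2\pi)^{2m^2}\lambda^{-m^2}(nv)^{-m^2}=(2\pi)^{-2m^2}$, and $\mathcal N=1$. This proves (ii) at the edge.

In the bulk put $\Xi=\lambda^{-1/2}(\bar\bze+\hat Z\bze\hat Z^*)$. Then $\bar\bz^{-1}Z\bz^{-1}Z^*=te^L$, where $L=H-\Xi+O(1/n)$ and, exactly, $\tr L=\tr H-4\log|\det T|$. At $\log t$ we have $\psi'=1-y$ and $\psi''=\theta a$. Hence
\[
\mathcal B=e^{nm\phi}|\det T|^{-2n(1-y)}\exp\Big(\frac{n\theta}4\tr\big[a(H-\Xi)^2-H^2\big]+o(1)\Big).
\]
The matrix $\Xi$ lies in the complexification of the $q$-dimensional space of the $H$. As $1-a=\theta v$, the Gaussian integral over $H$ equals $(4\pi/(n\theta^2v))^{q/2}e^{\lambda\tr\Xi^2/4}$. Also $dZ\sim t^{2m^2}2^{-q}dH\,d\hat Z$, and $\varpi_{n'}$ contains a further factor $\det(1+ZZ^*)^{-m}$. The constants multiply to
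\[
\Big(\frac n{2\pi}\Big)^{2m^2}\lambda^{-m^2}\Big(\frac{t\,ya}{1+t}\Big)^{2m^2}\Big(\frac{\pi}{n\theta^2v}\Big)^{q/2}=(2\pi)^{-2m^2}\pi^{q/2}\mathcal N .
\]
This proves (ii) in the bulk.
\end{proof}

\subsection{Integration over $X$}

Split $X$ into $N$ blocks $X_j\in\C^{\dd\times m}$, and put
\[
\mathcal G(X)=(X^*X,\,X^*GX,\,X^TDX),\qquad p_0=(n/2\pi)^{m^2+s}v^{-m^2/2}a^{-s}.
\]
The map $\mathcal G$ takes values in a real space of dimension $2m^2+2s$. By \eqref{eq:H} there are $cN$ disjoint pairs $(j,j')$ with $g_{j'}-g_j\ge c$; pair the smallest values with the largest. We call these the separated pairs.

\begin{lemma}\label{lem:llt}
Let $\mathcal E(X)=\sum_j\mathcal E_j(X_j)$, where the $\mathcal E_j$ are real quadratic forms with $c\|x\|^2\le\mathcal E_j(x)\le\Gamma\|x\|^2$. Let $\mathbb P$ be the probability measure proportional to $e^{-n\mathcal E}dX$. For large $N$ the measures $d\mathbb P_\gamma=\delta(\mathcal G(X)-\gamma)\,d\mathbb P$ are weakly continuous in $\gamma$, and their masses satisfy $p(\gamma)\lesssim\Gamma^{O(1)}p_0$.

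If $\Gamma=O(1)$, then $p$ differs uniformly by $o(p_0)$ from the normal density with the mean and covariance of $\mathcal G$. In that case, if $Q$ is a sum of uniformly bounded quadratic forms in the individual blocks, then for every $l$
\begin{equation}\label{eq:cond}
\int\big|\sqrt n\,(Q-\E Q)\big|^l\,d\mathbb P_\gamma\lesssim_l p_0 .
\end{equation}
\end{lemma}

\begin{proof}
Pairing the $j$-th summand of $\mathcal G$ with $\Theta=(\Theta_1,\Theta_2,\Theta_3)$ gives a quadratic form of norm at least $c(\|\Theta_1+g_j\Theta_2\|+\sqrt{g_j}\|\Theta_3\|)$. For at least one member of each separated pair this is at least $c\|\Theta\|$. So the characteristic function of $\sqrt n\,\mathcal G$ is bounded in modulus by $(1+c\|\Theta\|^2/(n\Gamma^2))^{-cn}$. Fourier inversion gives a continuous density $p$ with the stated bound. The central limit theorem and dominated convergence give the normal approximation.

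Divide the blocks into two groups, each containing half of the separated pairs, and write $\mathcal G=\mathcal G_1+\mathcal G_2$ and $Q=Q_1+Q_2$. The densities $p^{(1)},p^{(2)}$ of $\mathcal G_1,\mathcal G_2$ are continuous and obey the same bound as $p$. Consider any weak limit of mollifications of $\delta(\mathcal G-\gamma')d\mathbb P$, as the width tends to zero and $\gamma'\to\gamma$. Its marginal on the first group is $p^{(2)}(\gamma-\mathcal G_1)d\mathbb P$. It therefore gives no mass to the critical points of $\mathcal G$, since these are critical for $\mathcal G_1$, and the latter form a null set. So the limit is the coarea measure $\mathbb P_\gamma$, which proves continuity. The same marginal gives \eqref{eq:cond} for $Q_1$, and $Q_2$ is treated symmetrically.
\end{proof}

By this continuity we may insert $\int\delta(X^TDX-B)\,dB$ in Proposition \ref{prop:KR}. Change variables by $C=\mu^{-1/2}\sC$ and $B=C+(\lambda\mu)^{-1/2}\sB$. Then $|\det C|^{-2m}dB\,dC=\mu^{-\epsilon m}\lambda^{-s}d\nu$, and
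\begin{equation}\label{eq:scaled}
\E\sum f=\int f\,\Big(\int\hat\Phi\,d\sigma\Big)\,d\nu ,
\end{equation}
where $d\sigma$ is a multiple of $\delta(\mathcal G(X)-\gamma)dX$ with $\gamma=(1,T^*T,CT)$. The volumes of Stiefel manifolds, Stirling's formula and Laplace's method give
\[
\mathsf v_m=\frac{(2\pi)^{m(m+1)/2}}{2^{m^2}\prod_{j<m}j!},\qquad
\mathsf v_{n-m}\sim\Big(\frac{e\pi}n\Big)^{nm}\Big(\frac n{2\pi}\Big)^{m^2/2}\Big(\frac n\pi\Big)^{m^2},\qquad
\mathsf w_n\sim\Big(\frac{2\pi}n\Big)^s .
\]
Let $\mathcal E$ be any form as in Lemma \ref{lem:llt} that takes a constant value $\mathcal E_\gamma$ on $\{\mathcal G=\gamma\}$. With $\mathsf c=(2\pi)^{-2s-m/2}\prod_{j<m}j!$ we obtain, uniformly,
\begin{equation}\label{eq:sigma}
d\sigma=(\mathsf c+o(1))\det(1-C^*C)^{m-\epsilon/2}\;\mathcal R\;\frac{d\mathbb P_\gamma}{p_0},
\qquad
\mathcal R=\frac{e^{nm\phi+n(\mathcal E_\gamma-m)}\,(n/\pi)^{nm}\int e^{-n\mathcal E}dX}{|\det T|^{2n(1-y)}\det(1-C^*C)^{n/2}} .
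\end{equation}
We use one choice of $\mathcal E$ to find the limit of the inner integral in \eqref{eq:scaled}, and another to bound it.

\begin{lemma}\label{lem:point}
For fixed $(\tau,\sC)$ we have $\int\hat\Phi\,d\sigma\to\mathsf c\,(2\pi)^{-2m^2}e^{-\mathcal V}\mathcal I$.
\end{lemma}

\begin{proof}
Write $T^*T=e^H$, so that $\sqrt\lambda H\to\tau+\tau^*$. We use the coordinates $X^*h(G)X$, $X^*(G-1)X$ and $X^TDX$ for $\mathcal G$; this change has Jacobian $1$. At $\gamma$ they equal $1+(1-y)H$, $H$ and $C$, up to $o(n^{-1/2})$. For both forms chosen below they are asymptotically uncorrelated, and their real coordinates have asymptotic variances $1/n$, $v/n$ and $a/n$. So the maximum of the normal density is asymptotic to $p_0$.

In the bulk take $\mathcal E=y\|X\|^2+(1-y)\|DXR\|^2$, so that $\mathcal E_\gamma=m$. A row of $X$ has covariance $n^{-1}(y+(1-y)ge^{-H})^{-1}$. Expanding in $H$ gives
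\[
\log\mathcal R=-\tfrac n2\theta a\tr H^2+\tfrac n2\|C\|^2+o(1),\qquad
\E X^*\varphi(G)X=\av{\varphi/h}+(1-y)\av{g\varphi/h^2}H+O(1/n).
\]
By \eqref{eq:mom} the three coordinates have means $1+(1-y)H$, $\theta vH$ and $0$, up to $O(1/n)$. Hence
\[
p(\gamma)/p_0=\exp\Big(-\frac{na^2}{2v}\tr H^2-\frac n{2a}\|C\|^2\Big)+o(1).
\]
Since $a+\theta v=1$, it follows that $\mathcal R\,p(\gamma)/p_0\to e^{-\mathcal V}$.

At the edge take $\mathcal E=\tr X(1+C^*C)X^*-\re\tr C^*X^TDX$. Then $n(\mathcal E_\gamma-m)=-\frac12\tr S(\tau+\tau^*)$. If $c_i$ are the singular values of $C$, the eigenvalues of $\mathcal E$ are $1+c_i^2\pm c_i\sqrt{g_j}$. Moreover
\[
\big\langle\log\big((1+c_i^2)^2-gc_i^2\big)\big\rangle+\log(1-c_i^2)=-\tfrac v2c_i^4+O(c_i^6).
\]
Thus $\log\mathcal R\to\frac14\tr S^2-\frac12\tr S(\tau+\tau^*)$. Also
\begin{align*}
\E X^*\varphi(G)X&=\av\varphi+\av{(g-1)\varphi}\,C^*C+O(1/n),\\
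\E X^T\varphi(G)DX&=\av{g\varphi}\,C+O(n^{-3/4}).
\end{align*}
So $p(\gamma)/p_0\to\exp(-\frac12\tr(\tau+\tau^*-S)^2)$, and again $\mathcal R\,p(\gamma)/p_0\to e^{-\mathcal V}$.

In both regimes $p(\gamma)\asymp p_0$. By \eqref{eq:cond} and the means just computed, the hypotheses of Lemma \ref{lem:ferm}(ii) hold in probability under $\mathbb P_\gamma/p(\gamma)$. By \eqref{eq:E} and \eqref{eq:cond}, all moments of $\beta\|E\|$ are bounded. So $\hat\Phi$ is uniformly integrable by Lemma \ref{lem:ferm}(i), and the claim follows.
\end{proof}

\begin{lemma}\label{lem:dom}
For every $l$ and all large $N$ we have $\int\hat\Phi\,d\sigma\lesssim_l|\det\sC|^{2\dd}\,\ell^{-l}$, uniformly in $(\tau,\sC)$.
\end{lemma}

\begin{proof}
Put
\[
\Delta=\|R\|^2-\sum_i|z_i|^{-2}+\|CK^{-1}\|^2 .
\]
The Schur form of $R$ shows that $\|T-1\|^2+\|C\|^2\lesssim\Delta+1/n$.

For $0\le\vartheta\le1-c$ consider the following Hermitian form in two independent $n\times m$ matrices:
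\[
\mathfrak h(X,\tilde X)=(1-\vartheta)\Big(\|X\|^2+\|(\epsilon\tilde X-DXR\bar C)\bar K^{-1}\|^2\Big)
+\vartheta\Big(\|DXR\|^2+\|(D\tilde X\bar R-X\bar C)\bar K^{-1}\|^2\Big).
\]
Take $\mathcal E(X)=\frac12\mathfrak h(X,\bar X)$. On $\{\mathcal G=\gamma\}$ the four matrices inside the norms are the orthonormal frames $X$, $WX'$, $Y$ and $X'$. So $\mathcal E_\gamma=m$, and Lemma \ref{lem:llt} applies with $\Gamma\lesssim1+\Delta$.

The determinant of a positive Hermitian matrix is at most that of its real part, by concavity of $\log\det$. Hence $(n/\pi)^{nm}\int e^{-n\mathcal E}dX\le(\det\mathfrak h)^{-1/2}$. Diagonalize the normal matrix $D$. Then $\mathfrak h$ splits into $n$ forms $\mathfrak h_g$ in pairs of rows $(x,\tilde x)$, one for each eigenvalue $\varsigma$ of $D$, where $\varsigma^2=\epsilon g$. In the variables $x$ and $x'=(\epsilon\tilde x-\varsigma xR\bar C)\bar K^{-1}$ we have
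\[
\mathfrak h_g=(1-\vartheta)|(x,x')|^2+\vartheta|(x,x')M_g|^2,
\]
where
\[
M_g=\begin{pmatrix}\varsigma R&\Upsilon_g\\0&\epsilon\varsigma\bar K\bar R\bar K^{-1}\end{pmatrix},\qquad
\Upsilon_g=(gR\bar C\bar R-\bar C)\bar K^{-1}.
\]
The eigenvalues of $M_g$ have squared moduli $g|z_i|^{-2}$, each taken twice. Expand $\det(1-\vartheta+\vartheta M_gM_g^*)$ in the squared Frobenius norms of the exterior powers of $M_g$. Bound each of these below by the sum of the squared moduli of its eigenvalues, and keep the excess in the first power. This gives
\begin{equation}\label{eq:key}
\det(1-C^*C)\det\mathfrak h_g\ge\prod_{i=1}^m\Big(1-\vartheta+\frac{\vartheta g}{|z_i|^2}\Big)^2
\Big(1+c\vartheta\Big[g\Big(\|R\|^2-\sum_i|z_i|^{-2}\Big)+\|\Upsilon_g\|^2\Big]\Big).
\end{equation}
Since $g'\Upsilon_g-g\Upsilon_{g'}=(g-g')\bar C\bar K^{-1}$, the square brackets for the two members of a separated pair add up to at least $c\Delta$. Therefore
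\[
\mathcal R\le\frac{e^{nm\phi}}{|\det T|^{2n(1-y)}}\exp\Big(-n\sum_i\big\langle\log(1-\vartheta+\vartheta g|z_i|^{-2})\big\rangle\Big)\,(1+c\vartheta\Delta)^{-cn}.
\]

In the bulk take $\vartheta=1-y$. The product of the first two factors is bounded, by \eqref{eq:mom}. At the edge take $\vartheta=c_1\min(\Delta,1)$. The product of the first two factors is then $\exp O(1+n\vartheta^2)$. Since $\vartheta\Delta\ge\vartheta^2/c_1$, it is absorbed by the square root of the last factor once $c_1$ is small. So
\begin{equation}\label{eq:R}
\mathcal R\lesssim(1+c\Delta)^{-cn}\ \text{ in the bulk},\qquad
\mathcal R\lesssim\big(1+c\Delta\min(\Delta,1)\big)^{-cn}\ \text{ at the edge}.
\end{equation}

We combine \eqref{eq:R} with \eqref{eq:sigma}, Lemma \ref{lem:ferm}(i) and the bound $p(\gamma)\lesssim(1+\Delta)^{O(1)}p_0$. In the bulk $\ell^2\lesssim1+n\Delta$ and $\beta\|E\|\lesssim1$, and the lemma follows. At the edge it follows in the same way when $\Delta$ exceeds a small constant, since $\ell+\beta\|E\|\lesssim\sqrt n$.

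It remains to treat small $\Delta$ at the edge. There $\mathcal R\lesssim e^{-cn\Delta^2}$, and $\mathcal E$ differs from
\[
\|X\|^2-\re\tr K^{-2}C^*X^TDXR
\]
by a Hermitian form of norm $O(\Delta)$. The second term has norm $O(\|C\|)$ and changes sign under $X\mapsto iX$. Hence $\E X^*GX=1+O(\Delta)$ and $\E X^TGDX=O(\|C\|)$. Put $r=\sqrt n\,\|T^*T-\E X^*GX\|$. By \eqref{eq:cond} and \eqref{eq:E}, for every $l$,
\[
p(\gamma)\lesssim_l p_0(1+r)^{-l},\qquad \int(\beta\|E\|)^l\,d\mathbb P_\gamma\lesssim_l p_0\,\ell^{\,l}.
\]
As $\tr\tau^2=O(1)$, we have
\[
\|\tau\|\lesssim1+\|\tau+\tau^*\|\lesssim1+\sqrt n\big(\|T^*T-1\|+\|T-1\|^2\big)\lesssim1+r+\sqrt n\,\Delta .
\]
Also $\|\sC\|^2\lesssim\sqrt n\,\Delta$. So $\ell\lesssim1+r+\sqrt n\,\Delta$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{th:main}]
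By \eqref{eq:scaled}, Lemmas \ref{lem:point} and \ref{lem:dom} and dominated convergence, it suffices to show that $|\det\sC|^{2\dd}\ell^{-l}$ is $\nu$-integrable for large $l$. The measure $|\det\sC|^{2\dd}d\nu$ is homogeneous under dilations of $\tau$ and of $\sC$. So we need only check that it is finite on $\{\|\tau\|,\|\sC\|\le1\}$.

Bring $\sC$ to its normal form under unitary congruence, with singular values $c_1\le\dots\le c_k$, each of multiplicity $\dd$. The radial part of $d\sC$ is proportional to $\prod_{i<j}(c_j^2-c_i^2)^{\dd^2}\prod_ic_i\,dc_i$. For $i\le j$ the $(i,j)$ block of $\sB=\sC\tau$ is $O(c_i)$. So the admissible $\sB$ have volume $O(\prod_ic_i^2\prod_{i<j}c_i^{2\dd^2})$. Finally $|\det\sC|^{2\dd-2m}=\prod_ic_i^{-2\dd^2(k-1)}$. The product of these three expressions is $O(\prod_ic_i^3\,dc_i)$, which is integrable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ring}]
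Condition \eqref{eq:H} holds for large $N$. Let $y(r)$ be the maximizer in the statement. It is continuous. Where $0<y<1$ it satisfies
\[
\int\frac{yr^2}{yr^2+(1-y)g}\,d\chi(g)=y .
\]
This gives $dy/d\log r^2=a/v$, with $a$ and $v$ computed from $\chi$, and $y(0+)=\chi(\{0\})$. By \eqref{eq:k1} the normalized local density in the bulk is $a/(\pi v|z_0|^2)$. Averaging over $z_0$ shows that the mean empirical distribution converges vaguely to $\mathfrak m$ on the open ring $\{z\ne0:\ 0<y(|z|)<1\}$, which has mass $1-\chi(\{0\})$. By Weyl's inequality, the product of the $l$ largest eigenvalue moduli is at most the product of the $l$ largest singular values. This forces the remaining mass $\chi(\{0\})$ to the origin. So the mean distribution converges weakly to $\mathfrak m$.

Lemma \ref{lem:cft} with $m=1$ and \eqref{eq:vac} give
\[
\E|\det(z-A)|^2\lesssim n^2\exp\Big(n\max_{0\le y\le1}\big\langle\log(y|z|^2+(1-y)g)\big\rangle\Big).
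\]
The upper limit of the maximum is at most the same maximum for $\chi$. The latter equals the potential $\int\log|z-z'|^2d\mathfrak m(z')$, because both are radial, agree for large $|z|$, and have derivative $y(|z|)$ in $\log|z|^2$.

Let $\mathfrak m'$ be a subsequential limit in law of the empirical distribution. Average its potential against a smooth compactly supported probability density. By Jensen's and Markov's inequalities, this average is almost surely at most the corresponding average for $\mathfrak m$. Since $\E\mathfrak m'=\mathfrak m$, the two are almost surely equal. Hence $\mathfrak m'=\mathfrak m$.
\end{proof}

\section{Open problems}

For $k=2$ it should be possible to reduce the bulk integral in \eqref{eq:main} to the closed expressions obtained in \cite{CXLR}. We have not done this. Nor have we shown that the limiting correlation functions determine a unique point process, which requires bounds on their growth in $k$. For the CSE, Proposition \ref{prop:KR} and \eqref{eq:Phi} give the density exactly, but we have not reduced it to a fixed number of integrations as in Theorem \ref{th:exact}.

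Condition \eqref{eq:H} excludes weakly open systems, for which the variance of the $g_j$ tends to zero. Proposition \ref{prop:KR} still holds there. It may give the higher correlation functions in the regime of \cite{SFT}, and the crossover from that regime to the limits found here.

\begin{thebibliography}{99}\small
\bibitem{WF} Y. Wei and Y. V. Fyodorov, On the mean density of complex eigenvalues for an ensemble of random matrices with prescribed singular values, J. Phys. A 41 (2008) 502001.
\bibitem{FZ} J. Feinberg and A. Zee, Non-Gaussian non-Hermitian random matrix theory: phase transition and addition formalism, Nucl. Phys. B 501 (1997) 643.
\bibitem{GKZ} A. Guionnet, M. Krishnapur and O. Zeitouni, The single ring theorem, Ann. of Math. 174 (2011) 1189.
\bibitem{RV} M. Rudelson and R. Vershynin, Invertibility of random matrices: unitary and orthogonal perturbations, J. Amer. Math. Soc. 27 (2014) 293.
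\bibitem{HL} U. Haagerup and F. Larsen, Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras, J. Funct. Anal. 176 (2000) 331.
\bibitem{BES} Z. Bao, L. Erd\H os and K. Schnelli, Local single ring theorem on optimal scale, Ann. Probab. 47 (2019) 1270.
\bibitem{KK} M. Kieburg and H. K\"osters, Exact relation between singular value and eigenvalue statistics, Random Matrices Theory Appl. 5 (2016) 1650015.
\bibitem{KNS} J. P. Keating, M. Novaes and H. Schomerus, Model for chaotic dielectric microresonators, Phys. Rev. A 77 (2008) 013834.
\bibitem{HKKU} R. Hamazaki, K. Kawabata, N. Kura and M. Ueda, Universality classes of non-Hermitian random matrices, Phys. Rev. Research 2 (2020) 023286.
\bibitem{AAKP} G. Akemann, N. Ayg\"un, M. Kieburg and P. P\"a\ss ler, Complex symmetric, self-dual, and Ginibre random matrices: analytical results for three classes of bulk and edge statistics, J. Phys. A 58 (2025).
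\bibitem{SFT} H.-J. Sommers, Y. V. Fyodorov and M. Titov, $S$-matrix poles for chaotic quantum systems as eigenvalues of complex symmetric random matrices, J. Phys. A 32 (1999) L77.
\bibitem{KiKo} R. Killip and R. Kozhan, Matrix models and eigenvalue statistics for truncations of classical ensembles of random unitary matrices, Comm. Math. Phys. 349 (2017) 991.
\bibitem{AFS} G. Akemann, Y. V. Fyodorov and D. V. Savin, Spectral density and eigenvector nonorthogonality in complex symmetric random matrices, arXiv:2511.21643.
\bibitem{XC} Z. Xiao, Z. Chen et al., Exact joint eigenvalue densities of non-Hermitian random matrices are Calogero scattering states, arXiv:2609.00164.
\bibitem{CXLR} Z. Chen, Z. Xiao, Y. Liu and S. Ryu, Duality between the level statistics of Hermitian and non-Hermitian random matrices, arXiv:2609.00162.
\bibitem{CXR} Z. Chen, Z. Xiao and S. Ryu, Universal eigenvector statistics of non-Hermitian random matrices, arXiv:2609.22079.
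\bibitem{Fy} Y. V. Fyodorov, Kac--Rice inspired approach to non-Hermitian random matrices, arXiv:2506.21058.
\bibitem{MO} A. Maltsev and M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, arXiv:2310.11429.
\bibitem{Z} M. R. Zirnbauer, Supersymmetry for systems with unitary disorder: circular ensembles, J. Phys. A 29 (1996) 7113.
\bibitem{WK} Y. Wei and B. A. Khoruzhenko, O(N) colour-flavour transformations and characteristic polynomials of real random matrices, arXiv:0901.0746.
\bibitem{Fo} P. J. Forrester, Dualities for characteristic polynomial averages of complex symmetric and self dual non-Hermitian random matrices, arXiv:2411.07356.
\bibitem{ZS} K. \.Zyczkowski and H.-J. Sommers, Truncations of random unitary matrices, J. Phys. A 33 (2000) 2045.
\bibitem{Howe} R. Howe, Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond, Israel Math. Conf. Proc. 8 (1995) 1.
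\bibitem{Hel} S. Helgason, Groups and Geometric Analysis, Academic Press, 1984, Chapter V.
\bibitem{Fo06} P. J. Forrester, Quantum conductance problems and the Jacobi ensemble, J. Phys. A 39 (2006) 6861.
\end{thebibliography}

\end{document}
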